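\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\tG}{\tilde G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\sM}{\mathsf M}
\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lift}{Lift}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
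\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The discrete automorphic spectrum of higher metaplectic covers of $\Sp(2r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the genuine discrete automorphic spectrum of the $N$-fold metaplectic cover of $\Sp(2r)$ over a number field, for every $r$ and every $N\geq3$ not divisible by $4$. The spectrum is indexed by discrete Arthur parameters, and the character of each summand is given by a multiplicity formula. In particular, every genuine discrete automorphic representation has a Shimura lift to a general linear group, with no local condition. The proof compares the complete trace formula of the cover with that of $\Sp(2r)$ or of its twofold cover.
\end{abstract}

\tableofcontents

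\section{Introduction}

Most of what is known about the automorphic spectrum of a classical group comes from comparing its trace formula with those of other groups. For $\Sp(2r)$ this method gave Arthur's classification \cite{A8}. For the twofold cover $\Mp(2r)$, W.-W.~Li \cite{L1} defined endoscopic transfer as a first step towards the same goal. That goal has since been reached by Gan and Ichino \cite{GI} and by Li \cite{L4,L5}.

If the number field $F$ contains the $N$-th roots of unity, then $\Sp(2r,\A)$ also has an $N$-fold cover $\tG$. Its genuine unramified representations have Satake parameters in $\SO(2r+1,\C)$ when $N$ is odd, and in $\Sp(2r,\C)$ when $N$ is even. The generalized Shimura correspondence predicts that the Satake parameters of a genuine automorphic representation are those of an automorphic representation of $\GL(2r+1)$ or $\GL(2r)$. Beyond this, one wants a stable trace formula for $\tG$ and a multiplicity formula for its discrete spectrum. This article answers these questions when $4\nmid N$.

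Write $N=en$ with $n$ odd and $e\in\{1,2\}$. A comparison of trace formulas needs four ingredients, which we choose as follows.
\begin{enumerate}
\item The second group is $G':=\tG/\mu_n$. It is $\Sp(2r)$ if $e=1$ and $\Mp(2r)$ if $e=2$.
\item Conjugacy classes are related by the power map $G'\to\tG$, $\gamma\mapsto\gamma^n$.
\item A character $\Theta$ of $G'$ over a local field is lifted to a genuine function on $\tG$ by
\[ |D(\delta)|^{1/2}\Lift\Theta(\delta)=|n|^{-r/2}\sum_{\gamma^n=\delta}|D(\gamma)|^{1/2}\Theta(\gamma) \]
for $\delta$ in the image of the power map.
\item A weighted orbital integral $J_M(\gamma^n,\cdot)$ is matched with the sum of the integrals $J_M(z\gamma,\cdot)$, where $z$ runs over the $n$-torsion of the split centre of $M$.
\end{enumerate}

Our results are the following.
\begin{description}
\item[Shimura lift] (Theorems \ref{th:weak} and \ref{th:Sp}). Every genuine discrete automorphic representation of $\tG$ is nearly equivalent to a discrete automorphic representation of $G'$. It therefore has a weak lift to $\GL(2r+1)$ or $\GL(2r)$, and its partial Rankin--Selberg $L$-functions have meromorphic continuation.
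\item[Trace formula] (Theorem \ref{th:comp}). The discrete part of the trace formula of $\tG$ is the lift of that of $G'$. Combined with \cite{A7} or \cite{L4}, this expresses it by stable distributions on linear groups.
\item[Multiplicity formula] (Theorem \ref{th:Sp}). The genuine discrete spectrum is a sum $\bigoplus_\psi L^2_\psi(\tG)$ over the discrete Arthur parameters. For $S$ large, the part of $L^2_\psi(\tG)$ unramified outside $S$ has finite length, and its character is
\[ \sum_{\prod\chi_v=\epsilon_\psi}\ \prod_{v\in S}\Lift_v\Theta(\psi_v,\chi_v). \]
\item[Image] (Corollary \ref{cor:gen}). A generic parameter that occurs for $G'$ occurs for $\tG$ exactly when all its local irreducible summands have determinant trivial on $\mu_n$.
\item[General linear groups] (Theorem \ref{th:GL}). The covers of $\GL(m)$ that occur in Levi subgroups of $\tG$ satisfy multiplicity one and strong multiplicity one.
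\end{description}

The power map was used by Flicker \cite{Fl} to settle the case of $\GL(2)$. For covers of $\GL(r)$ it was studied by Kazhdan and Patterson \cite{KP}, and by Flicker and Kazhdan \cite{FK}, whose global results assume local cuspidality conditions. Mezo \cite{Me} compared the full invariant trace formulas for $\GL(r)$ under a restriction on the degree; the sum over $z$ in item 4 comes from his work. For symplectic groups, Li \cite{L3} defined stable conjugacy in every degree. Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK,Ka} developed doubling integrals aimed at the Shimura lift, and \cite{Ka} obtains the lift for $N=2$. Friedberg and Offen \cite{FO} approach the cubic cover of $\SL(3)$ by a relative trace formula. To our knowledge, the Shimura lift of all cuspidal representations of $\tG$ was not known for any $N\geq3$ and $r\geq2$.

The main difficulty is that weighted orbital integrals cannot be avoided. The method of Arthur and Clozel \cite{AC} would require a study of their singularities at every place. We match them for all test functions only at the complex places. At the finite places we use a small family of functions that can be matched exactly: functions with regular support, units of Hecke algebras, Euler--Poincar\'e functions, and functions induced from these. Positivity makes up for the small size of this family. It shows first that near equivalence classes have finite length, and then that parameters which are not discrete do not occur in the discrete spectrum.

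The article is arranged as follows.
\begin{itemize}
\item In \S2 we study the power map and the lifting of characters.
\item In \S3 we state the theorems and define the matching of functions.
\item In \S4 and \S5 we construct matching functions at the complex and the finite places. The weighted fundamental lemma is proved in \S\ref{sec:FL}.
\item In \S6 we compare the trace formulas.
\item In \S7 we deduce the description of the discrete spectrum.
\end{itemize}

We close with the limits and the inputs of this work. We do not treat degrees divisible by $4$. We also do not prove that each local function $\Lift_v\Theta(\psi_v,\chi_v)$ is a character, although the global sum is one. We use the weighted fundamental lemma for Lie algebras, whose non-split case is proved in the preprint \cite{HD} of Halleck-Dub\'e. All results except Theorem \ref{th:weak} also use the classification for $G'$ in \cite{A8} (completed by \cite{AGIKMS,HD}) or in \cite{GI,L4,L5}.

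\subsection*{Conventions}

\paragraph{Fields} Throughout, $N=en$ with $n\geq3$ odd and $e\in\{1,2\}$. The number field $F$ contains $\mu_N$, which we identify with a subgroup of $\C^\times$. All archimedean places of $F$ are therefore complex. We write $k$ for a local field, $|\cdot|$ for its normalized absolute value, and $\fo,\varpi,q,p$ for the usual objects when $k$ is non-archimedean. If $e=2$ we fix a non-trivial character of $\A/F$.

\paragraph{Groups} Let $T_0$ be the diagonal torus of $\Sp(2r)$. Levi subgroups are assumed to contain $T_0$. \emph{From now on $G$ is any Levi subgroup of $\Sp(2r)$}, so it is a product of general linear groups and a symplectic group. We write $K$ for its standard maximal compact subgroup, $W=W^G$ for its Weyl group and $D=D^G$ for the Weyl discriminant. The symbols $A_M$, $\fa_M^L$, $\mathcal P(M)$, $v_M^Q$, $d_M^L(\cdot,\cdot)$ and $f_Q$ are Arthur's \cite{A3}. The normalized Jacquet functor is $r_P$. The same measures are used for all covers.

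\paragraph{Representations} Representations are genuine. Test functions are anti-genuine, compactly supported and $K$-finite. A \emph{virtual representation} is a formal complex combination of irreducible representations. It is \emph{finite} if it has finitely many terms, and we then identify it with its character. Over a non-archimedean field it is \emph{admissible} if, for each compact open subgroup, only finitely many terms have fixed vectors. For harmonic analysis on covers, including local integrability of characters, see \cite[II]{L2}.

\section{The metaplectic covers}

\subsection{Basic properties}

Let $\tG$ be the restriction to $G(k)$, or to $G(\A)$, of Matsumoto's $N$-fold cover of $\Sp(2r)$. Put $G':=\tG/\mu_n$. The preimages of a subgroup $H$ are written $\tilde H$ and $H'$. Both covers split over $G(F)$ and at the complex places. We use three facts over a local field.
\begin{description}
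\item[(C1)] Two elements of $G'$ commute if their images in $G(k)$ do \cite[Ch.~2, II.5]{MVW}.
\item[(C2)] If $V_1\perp V_2$ are symplectic subspaces, the preimages of $\Sp(V_1)$ and $\Sp(V_2)$ commute, because these groups are perfect. Hence $\tG$ is the central product of the covers of the factors of $G$.
\item[(C3)] If $T$ is a maximal torus, the centre of $\tilde T$ is the preimage of the group $T(k)^n$ of $n$-th powers.
\end{description}
For regular elements, (C3) is the description of good elements in \cite{L3} when $4\nmid N$. This suffices, because both subgroups are open.

Fix a finite set $S_0$ of places. It contains the archimedean places, those dividing $2N$, those ramified over $\Q$ or for the additive character, and those whose residue characteristic is at most $r$ or too small for Theorem \ref{th:WFL} applied to $\SL(m)$, $m\leq r$. Outside $S_0$ the group $K$ lifts to both covers. We write $f_K$ and $f'_K$ for the units of the two spherical Hecke algebras.

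\subsection{The power map}

For a Levi subgroup $M$ put $Z_M:=A_M[n]$, a group of order $n^{\dim A_M}$. It has odd order, so it lifts uniquely to a central subgroup of $M'$.

\begin{lemma}\label{lem:tors}
\begin{enumerate}
\item[(i)] The centralizer of $z\in Z_{T_0}$ is a Levi subgroup $L$, and $z\in Z_L$.
\item[(ii)] If $d_M^L(L_1,L_2)\neq0$, then $Z_M/Z_L=Z_{L_1}/Z_L\times Z_{L_2}/Z_L$.
\item[(iii)] If $T$ is an elliptic maximal torus of $M$, over $F$ or a completion, its rational $n$-torsion is $Z_M$.
\item[(iv)] Let $T$ be a maximal $F$-torus. An element of $T(F)$ that is an $n$-th power in every $T(F_v)$ is an $n$-th power in $T(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $z=\lambda(\zeta)$, where $\zeta$ generates $\mu_n$ and the cocharacter $\lambda\in\Z^r$ has coordinates in $(-n/2,n/2)$. Then $|\langle\alpha,\lambda\rangle|<n$ for every root $\alpha$, so $z$ and $\lambda$ have the same centralizer.

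(ii) The orders agree. If $z\in Z_{L_1}\cap Z_{L_2}$, its centralizer in $L$ is a Levi subgroup containing $L_1$ and $L_2$. It equals $L$, because $\fa_{L_1}\cap\fa_{L_2}=\fa_L$. So $z\in Z_L$.

(iii), (iv) The torus $T$ is a product of tori $E^\times$ and $E^1=\ker N_{E/E^\#}$, where the $E$ are fields and $E/E^\#$ is quadratic \cite[\S3]{L1}. We have $E^\times[n]=\mu_n$ and $E^1[n]=1$, which gives (iii). Kummer theory and Chebotarev's theorem give (iv) for $E^\times$. If $x\in E^1$ and $x=y^n$ in $E$, then $x^2=(y/\bar y)^n$, so $x$ is an $n$-th power in $E^1$.
\end{proof}

For $\gamma\in G'$, the $n$-th power of a lift of $\gamma$ to $\tG$ does not depend on the lift. We denote it by $\gamma^n$. This map commutes with conjugation, with $\mu_e$, and with the splittings over $G(F)$ and $K$. We call $\gamma$ \emph{$n$-regular} if $\gamma^n$ is regular semisimple.

\begin{lemma}\label{lem:power}
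Let $T$ be an elliptic maximal torus of $M$ over $k$. The power map is a homomorphism from $T'$ to the centre of $\tilde T$, with kernel $Z_M$.
\end{lemma}
\begin{proof}
By (C1), commutators in $\tilde T$ lie in $\mu_n$. Hence $(xy)^n=x^ny^n[y,x]^{n(n-1)/2}=x^ny^n$, and $x^n$ is central. The homomorphism $Z_{T_0}\to\mu_N$, $z\mapsto z^n$, is invariant under the Weyl group of $\Sp(2r)$, which contains $-1$. It is therefore trivial. Now apply Lemma \ref{lem:tors}(iii).
\end{proof}

\subsection{Lifting of characters}

\begin{definition}
Let $\Theta$ be a genuine invariant function on the regular set of $G'$. Let $\delta\in\tG$ be regular, with centralizer $T$ in $G$. If $\delta=\zeta\gamma^n$ with $\zeta\in\mu_N$ and $\gamma\in T'$, put
\[ |D(\delta)|^{1/2}\Lift\Theta(\delta):=\zeta\,|n|^{-r/2}\sum_{z\in T(k)[n]}|D(z\gamma)|^{1/2}\Theta(z\gamma). \]
Otherwise put $\Lift\Theta(\delta):=0$. For a finite set $S$ of places put $\Lift_S:=\bigotimes_{v\in S}\Lift_v$.
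\end{definition}

This is well defined by Lemma \ref{lem:power}. By (C3), every genuine invariant function vanishes at the regular elements not of the form $\zeta\gamma^n$.

Let $J_G$ denote orbital integrals normalized by $|D|^{1/2}$. Suppose that $J_G(\gamma^n,f)=J_G(\gamma,f')$ for all $n$-regular $\gamma$. The power map of a maximal torus has Jacobian $|n|^r$, so the Weyl integration formula gives
\begin{equation}\label{eq:weyl}
\Theta(f')=|n|^{-r/2}(\Lift\Theta)(f)
\end{equation}
for every finite virtual representation $\Theta$.

The character of $\Ind_L^G\tau$, at an element $\gamma$ elliptic in $M$, is given by
\begin{equation}\label{eq:vandijk}
|D^G(\gamma)|^{1/2}\Theta_{\Ind\tau}(\gamma)=\sum_{w\in W/W^L,\ M\subset{}^wL}|D^{{}^wL}(\gamma)|^{1/2}\Theta_{w\tau}(\gamma).
\end{equation}
It follows that $\Lift$ commutes with parabolic induction.

The finite virtual representations of $G'$ have a basis of elements $\Ind_L^G\tau$. Here $\tau$ runs, up to scalars and $W$-conjugacy, over the unramified twists of Arthur's elliptic tempered characters of $L'$. These twists are linearly independent on the elliptic set of $L'$ (\cite{A4}, \cite[II]{L2}). For $\GL(m)$ this is the basis of standard modules.

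\begin{lemma}\label{lem:kernel}
The kernel of $\Lift$ is spanned by the basis elements $\Ind_L^G\tau$ for which the central character of $\tau$ is non-trivial on $Z_L$.
\end{lemma}
\begin{proof}
Such an element is killed by the sum over $Z_M$, by \eqref{eq:vandijk}. Take a non-zero combination of the other basis elements, and a maximal $L$ occurring in it. On the elliptic set of $L'$, only the terms induced from $L$ contribute to \eqref{eq:vandijk}. Their sum is non-zero and $Z_L$-invariant, so its lift is non-zero.
\end{proof}

\subsection{Iwahori--Hecke algebras}\label{sec:hecke}

Let $v\notin S_0$. The genuine Iwahori--Hecke algebra of $\tG$ has a Bernstein presentation, going back to Savin \cite{Sa}; see \cite[Theorem 3.1]{DGW}. It is the affine Hecke algebra with parameter $q$ and lattice $nX_*(T_0)$, the lattice being realized by central elements of $\tilde T_0$. Its coroots are the Steinberg lifts of $\alpha^\vee(\varpi^N)$ for $\alpha$ long, and of $\alpha^\vee(\varpi^n)$ for $\alpha$ short. The same holds for $G'$, with $(e,1)$ in place of $(N,n)$.

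The power map on $T_0'$ is $W$-equivariant. It carries the coroots of $G'$ to those of $\tG$, because the Hilbert symbol satisfies $(x,x)^e=1$. So it induces an isomorphism of the two algebras, compatible with parabolic subalgebras. Both are the Iwahori--Hecke algebra of a linear group $G^\flat$. If $e=1$ then $G^\flat=G$. If $e=2$, one replaces the factor $\Sp(2r_0)$ of $G$ by the split group $\SO(2r_0+1)$; this identification uses the additive character.

We thus identify the Iwahori-spherical representations of $\tG$, $G'$ and $G^\flat$. The identification respects Jacquet functors and $K$-fixed vectors, and it defines Satake parameters.

\section{The correspondence}

\subsection{Statement of the theorems}

A \emph{Hecke family} is a family $c=(c_v)$ of Satake parameters at almost all places. Two families are identified if they agree almost everywhere. Let $L^2_c(\tG)$ be the part of the genuine discrete spectrum that belongs to $c$; any unitary central character is allowed.

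For an operator $A$ of finite order commuting with a representation $\Pi$, put $[A\mid\Pi]:=\sum_\lambda\lambda\ker(A-\lambda)$. Let $S\supset S_0$ be finite. The contribution of $c$ to the discrete part of the trace formula is the virtual representation of $\tG_S$ given by
\begin{equation}\label{eq:Idisc}
I^S_c(\tG)=\sum_{(M,c_M)}\frac1{|W(M,c_M)|}\sum_{w\in W(M,c_M)_{\rm reg}}\frac{\bigl[\sM(w)\mid(\Ind_M^GL^2_{c_M}(\tilde M))^{K^S}\bigr]}{|\det(1-w\mid\fa_M^G)|}.
\end{equation}
Here $(M,c_M)$ runs over the $W$-orbits of Hecke families of Levi subgroups that map to $c$. The group $W(M,c_M)$ is the stabilizer of $c_M$ in the relative Weyl group, and $w$ is regular if the determinant is non-zero. The global intertwining operators $\sM(w)$ define an action of $W(M,c_M)$. The same notation applies to $G'$.

\begin{theorem}\label{th:weak}
If $L^2_c(\tG)\neq0$, then $c$ is the image of a family $c_M$ with $L^2_{c_M}(M')\neq0$.
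\end{theorem}

\begin{theorem}\label{th:comp}
For all $c$ and all $S\supset S_0$, the representation $L^2_c(\tG)^{K^S}$ has finite length, $I^S_c(\tG)$ is finite, and
\[ I^S_c(\tG)=\Lift_S I^S_c(G'). \]
\end{theorem}

For $G=\GL(m)$ we identify genuine representations of $G'$ with representations of $G$, by the Weil index if $e=2$. We say that a discrete automorphic representation $\tau$ of $\GL(m,\A)$ \emph{descends} if $\Lift_v\tau_v\neq0$ for all $v$. We write $\tilde\tau$ for $L^2_c(\tG)$, where $c$ is the family of $\tau$.

\begin{theorem}\label{th:GL}
For $G=\GL(m)$, the genuine discrete spectrum is the sum of the spaces $\tilde\tau$, where $\tau$ runs over the discrete representations that descend. Each of these spaces is irreducible. For $S$ large, $\tilde\tau^{K^S}$ has character $\Lift_S\tau_S$.
\end{theorem}

Now let $G=\Sp(2r)$. A \emph{discrete parameter} $\psi$ is a formal sum of distinct self-dual discrete automorphic representations of general linear groups. If $e=1$ they are of orthogonal type, with total degree $2r+1$ and trivial product of central characters. If $e=2$ they are of symplectic type, with total degree $2r$. A \emph{parameter} is the sum of a discrete parameter and of terms $\tau\boxplus\tau^\vee$ with $\tau$ discrete. A parameter is determined by its Hecke family \cite{JS,MW1}, and we use the same letter for both. We need two results about $G'$, from \cite{A8} if $e=1$ and from \cite{GI,L4,L5} if $e=2$.
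\begin{description}
\item[(E1)] The discrete spectrum of $G'$ is the sum of the spaces $L^2_\psi(G')$ with $\psi$ discrete. There are finite abelian groups $\mathcal S_\psi\to\mathcal S_{\psi_v}$, a character $\epsilon_\psi$ of $\mathcal S_\psi$, and characters $\Theta(\psi_v,\chi_v)$ of representations of finite length, indexed by the characters $\chi_v$ of $\mathcal S_{\psi_v}$. For $S$ large, $L^2_\psi(G')^{K^S}$ has character $\sum_{\prod\chi_v=\epsilon_\psi}\prod_{v\in S}\Theta(\psi_v,\chi_v)$.
\item[(E2)] For any parameter $\psi$ and $S$ large, $I^S_\psi(G')$ is a linear combination of terms indexed by the elliptic endoscopic data $H$ and the parameters $\psi^H$ of $H$ that map to $\psi$. Each term is the product over $v\in S$ of the transfers of the stable characters of $\psi^H_v$.
\end{description}
Statement (E2) is the stable trace formula combined with \cite[Theorem 4.1.2]{A8}. For $e=2$ the transfer is that of \cite{L1}.

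\begin{theorem}\label{th:Sp}
For $G=\Sp(2r)$, the genuine discrete spectrum of $\tG$ is the sum of the spaces $L^2_\psi(\tG)$ with $\psi$ discrete. For such a $\psi$ and $S$ large, $L^2_\psi(\tG)^{K^S}$ has finite length and its character is
\[ \sum_{\prod\chi_v=\epsilon_\psi}\ \prod_{v\in S}\Lift_v\Theta(\psi_v,\chi_v). \]
\end{theorem}

\begin{corollary}\label{cor:gen}
Let $\psi$ be a discrete parameter with cuspidal summands. Then $L^2_\psi(\tG)\neq0$ if and only if
\begin{enumerate}
\item[(a)] $L^2_\psi(G')\neq0$, which always holds if $e=1$; and
\item[(b)] for every $v$, each irreducible summand of $\psi_v$ has determinant trivial on $\mu_n\subset F_v^\times$.
\end{enumerate}
\end{corollary}

\subsection{Matching of weighted orbital integrals}

Let $M\subset Q$, and let $\gamma\in M'$ be regular with centralizer $T$. Put
\[ J_M^Q(\gamma,f'):=|D(\gamma)|^{1/2}\int_{T(k)\backslash G(k)}f'(x^{-1}\gamma x)\,v_M^Q(x)\,dx. \]
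For $n$-regular $\gamma$, the same formula defines $J_M^Q(\gamma^n,f)$ on $\tG$, since $\gamma^n$ is central in $\tilde T$. We omit $Q$ when $Q=G$.

\begin{definition}
A pair $(f,f')$ of test functions on $\tG$ and $G'$ is \emph{matched} if, for all $M\subset L$ and all $n$-regular $\gamma\in M'$:
\begin{description}
\item[(M1)] $J_M^Q(\gamma^n,f)$ and $J_M^Q(\gamma,f')$ do not depend on $Q\in\mathcal P(L)$, so that we may write $J_M^L$;
\item[(M2)] $J_M^L(z\gamma,f')=J_M^L(\gamma,f')$ for $z\in Z_L$;
\item[(M3)] $J_M^L(\gamma^n,f)=\sum_{z\in Z_M/Z_L}J_M^L(z\gamma,f')$.
\end{description}
The pair is \emph{regular} if $f$ is supported on regular elements and $f'$ on $n$-regular elements.
\end{definition}

The definition also makes sense over any set of places. If $f_1$ satisfies (M1), Arthur's splitting formula \cite[Corollary 6.5]{A1} reads
\begin{equation}\label{eq:split}
J_M^Q(\gamma,f_1\otimes f_2)=\sum_{M\subset R\subset M_Q}J_M^R(\gamma,f_1)\,J_R^Q(\gamma,f_2).
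\end{equation}

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item[(i)] It suffices to check (M1)--(M3) for $\gamma$ elliptic in $M$.
\item[(ii)] A tensor product of matched pairs is matched, with $Z_M$ embedded diagonally.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) After conjugation in $M$, the element $\gamma$ is elliptic in some $M_1\subset M$. The descent formula \cite[I, \S8]{A3} gives
\[ J_M^Q(\gamma,\cdot)=\sum_{L_1\subset L}d_{M_1}^L(M,L_1)\,J_{M_1}^{Q_1}(\gamma,\cdot),\qquad Q_1\in\mathcal P(L_1). \]
This implies (M1), and also (M2) because $Z_L\subset Z_{L_1}$. When the coefficient is non-zero, $Z_M/Z_L\to Z_{M_1}/Z_{L_1}$ is bijective by Lemma \ref{lem:tors}(ii). This gives (M3).

(ii) Conditions (M1) and (M2) follow from \eqref{eq:split}. For (M3), sum the $R$-term of \eqref{eq:split} first over $Z_R/Z_L$. The first factor does not change, and the second becomes $J_R^L(\gamma^n,f_2)$, which is invariant under $Z_M$. Then sum over $Z_M/Z_R$.
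\end{proof}

\begin{theorem}[Weighted fundamental lemma]\label{th:FL}
For $v\notin S_0$, the pair $(f_K,f'_K)$ is matched.
\end{theorem}

\section{Transfer: the archimedean case}

\subsection{Invariant distributions}

Let $k=\C$ and $T=T_0(\C)$, and identify functions on both covers with functions on $G(\C)$. Normalized orbital integrals give an open surjection $f\mapsto f_T$ from the Harish-Chandra Schwartz space onto $\mathcal S(T)^W$. It maps the test functions onto the compactly supported $(T\cap K)$-finite elements \cite{CD}.

Canonically normalized weighted characters \cite{A6} give maps $f\mapsto\phi_L^Gf\in\mathcal S(T)^{W^L}$. They also give invariant distributions $I_M^L(\gamma,\varphi)$, for $\varphi\in\mathcal S(T)^{W^L}$, defined by
\begin{equation}\label{eq:JI}
J_M(\gamma,f)=\sum_{L\supset M}I_M^L(\gamma,\phi_L^Gf),\qquad \phi_G^Gf=f_T,\qquad I_M^M(\gamma,\varphi)=\varphi(\gamma).
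\end{equation}
We use the following properties.
\begin{description}
\item[(A1)] The $I_M^L$ satisfy the descent and splitting formulas \cite[I, \S\S8--9]{A3}. They are compatible with central translations and with automorphisms. The maps $\phi_L^G$ commute with multipliers.
\item[(A2)] There is a $b$ such that, for each $l$,
\[ |I_T^G(\gamma,\varphi)|\leq\|\varphi\|_l\,(1+|\log|D(\gamma)||)^b\,(1+\|H_T(\gamma)\|)^{-l}, \]
where $\|\cdot\|_l$ is a continuous seminorm \cite[\S5]{A5}.
\item[(A3)] Identify the centre $\mathcal Z$ of the enveloping algebra with the algebra of $(W\times W)$-invariant constant coefficient differential operators on $T$. For $u\in\mathcal Z$ there are differential operators $\partial_T^L(\gamma,u)$, with $\partial_T^T(\gamma,u)=u$, such that \cite[\S11]{A2}
\[ I_T^G(\gamma,u\varphi)=\sum_L\partial_T^L(\gamma,u)\,I_L^G(\gamma,\varphi). \]
\item[(A4)] Let $G\neq T$ and let $\varphi_1,\varphi_2$ come from test functions. Suppose that $\hat\varphi_2$ vanishes at all characters with non-trivial stabilizer in $W$. Then the spectral side of the invariant local trace formula (\cite[\S6]{A7}, \cite{MW2}) is zero, so
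\[ \sum_{L_1,L_2}d_T^G(L_1,L_2)\int_TI_T^{L_1}(\gamma,\varphi_1)\,I_T^{L_2}(\gamma,\varphi_2)\,d\gamma=0. \]
\end{description}

The algebra $\mathcal Z$ is generated by holomorphic and antiholomorphic operators. We recall the construction of $\partial_T^L$ for holomorphic $u$. One writes $u\in U(\mathfrak l)$ in radial form $\sum_i\Gamma_\gamma(X_i\otimes u_i(\gamma))$. Here $X_i$ is a symmetrized monomial in the root vectors, acting along the conjugacy class, and $u_i(\gamma)\in U(\mathfrak t)$. The radial form is computed by repeated use of
\[ (\gamma^{-\beta}-1)E_\beta Y=[Y,E_\beta]-\Gamma_\gamma(E_\beta\otimes Y). \]
For $L\neq T$, the operator $\partial_T^L(\gamma,u)$ is a linear combination, with constant coefficients, of the $u_i(\gamma)$ with $\deg X_i>\dim\fa_T^L$, conjugated by $|D^L|^{1/2}$. This has two consequences for $L\neq T$.
\begin{description}
\item[(A5)] The operator $\partial_T^L(\gamma,u)$ is holomorphic, and its coefficients are rational functions of the roots of $L$. They tend to $0$ when $|\gamma^\alpha|\to\infty$ for all $\alpha>0$.
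\item[(A6)] Let $\Omega\in\mathcal Z$ be the holomorphic Laplacian. Then $\partial_T^L(\gamma,\Omega)$ is a constant multiple of $(1-\gamma^\alpha)^{-1}(1-\gamma^{-\alpha})^{-1}$ if the roots of $L$ are $\pm\alpha$. It is zero if $L$ has higher semisimple rank.
\end{description}
For the limit in (A5), note that $u\in U(\mathfrak t)+\sum_{\beta<0}E_\beta U(\mathfrak l)$. All factors $(\gamma^{-\beta}-1)^{-1}$ stay bounded, and those with $\beta<0$ tend to $0$.

\subsection{Comparison of the invariant distributions}

For a function $\varphi$ on $T$ put $\varphi'(\gamma):=\varphi(\gamma^n)$. For $u\in\mathcal Z$ define $u'\in\mathcal Z$ by $(u\varphi)'=u'\varphi'$.

\begin{proposition}\label{prop:inv}
For all $M$, all $\varphi\in\mathcal S(T)^W$ and all $n$-regular $\gamma\in T$,
\begin{equation}\label{eq:inv}
I_M^G(\gamma^n,\varphi)=\sum_{z\in Z_M/Z_G}I_M^G(z\gamma,\varphi').
\end{equation}
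\end{proposition}
\begin{proof}
We use induction on $\dim G$, the case $G=T$ being trivial. We prove at the same time that the operator $\sum_{z\in Z_T/Z_G}\partial_T^G(z\gamma,u')$ is the pull-back of $\partial_T^G(\cdot,u)$ under the power map. Let $D_u$ be the second operator minus the first, regarded as an operator in the variable $\delta=\gamma^n$.

For $M\neq T$, identity \eqref{eq:inv} follows from the induction hypothesis by descent, as in Lemma \ref{lem:formal}(i). For $M=T$, let $\varepsilon(\varphi)(\delta)$ be the left side minus the right side. It is a smooth $W$-invariant function on the regular set.

\emph{Step 1: differential equations.} Apply (A3) to both sides, and sum the $L$-term on the right first over $Z_L/Z_G$. The terms with $T\neq L\neq G$ cancel by induction. Hence
\[ \varepsilon(u\varphi)=u\,\varepsilon(\varphi)+D_u\varphi. \]
We have $\Omega'=n^{-2}\Omega$ and
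\[ \sum_{\zeta\in\mu_n}\frac1{(1-\zeta t)(1-\zeta^{-1}t^{-1})}=\frac{n^2}{(1-t^n)(1-t^{-n})}. \]
So $D_\Omega=0$ by (A6). Computing $\varepsilon(\Omega u\varphi)$ in two ways now gives $[\Omega,D_u]=0$.

Let $u$ be holomorphic, and suppose that $D_u\neq0$. Its principal symbol $\sigma(\delta,\xi)$ is then constant along the cosets of the one-parameter subgroup dual to $\xi$. For a dense set of $\xi$ this subgroup is Zariski dense in $T$. By (A5), $\sigma$ is rational in $\delta$, so it does not depend on $\delta$. It also tends to $0$ at infinity, which is a contradiction. The antiholomorphic case is the same. Thus $\varepsilon$ commutes with $\mathcal Z$, and $D_u=0$ for all $u$.

\emph{Step 2: smoothness.} We use an argument of Harish-Chandra, as in \cite[Ch.~2, \S14]{AC}. Let $\rho(\delta)\leq1$ be the truncated distance to the singular set. By (A2) and Step 1, $u\,\varepsilon(\varphi)=O(\rho^{-1})$ for all $u\in\mathcal Z$. The algebra $\mathcal Z$ contains an elliptic operator, and the algebra of all constant coefficient operators is a finite $\mathcal Z$-module. Interior elliptic estimates therefore give a single $m_0$ such that every derivative of $\varepsilon(\varphi)$ is $O(\rho^{-m_0})$. Repeated integration along a segment leaving the singular set shows that every derivative is bounded.

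The singular set has real codimension $2$, so $\varepsilon(\varphi)$ extends smoothly to $T$. All these bounds keep the rapid decay and the continuity in (A2). Hence $\varepsilon$ is a continuous endomorphism of $\mathcal S(T)^W$.

\emph{Step 3: vanishing.} We use a symmetry argument borrowed from \cite{A7}. Let $\chi$ be a unitary character with trivial stabilizer. The map $\varphi\mapsto\widehat{\varepsilon(\varphi)}(\chi)$ is a tempered $W$-invariant eigendistribution of $\mathcal Z$. So it equals $a(\chi)\hat\varphi(\chi)$ for some number $a(\chi)$. The automorphism $g\mapsto{}^tg^{-1}$ gives $a(\chi)=a(\chi^{-1})$. Thus $\varepsilon$ is symmetric for the bilinear form $\int_T\varphi_1\varphi_2$.

Apply (A4) to $(\varphi_1,\varphi_2)$ and to $(\varphi_1',\varphi_2')$. In the first formula substitute $\gamma^n$ for $\gamma$, and in the second sum the integrand over $Z_T/Z_G$. By Lemma \ref{lem:tors}(ii) and induction, the terms with $L_1,L_2\neq G$ are then equal. What remains is
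\[ \int_T\bigl(\varepsilon(\varphi_1)\varphi_2+\varphi_1\varepsilon(\varphi_2)\bigr)=0. \]
By symmetry $\varepsilon(\varphi_2)=0$. We may take for $\hat\varphi_2$ the discriminant times any $\hat\varphi$ coming from a test function. Hence $a=0$ and $\varepsilon=0$.
\end{proof}

\subsection{Non-invariant transfer}

We now work over $F_\infty$ and put $T=T_0(F_\infty)$. Identity \eqref{eq:inv} remains true, with $Z_M$ embedded diagonally, by the proof of Lemma \ref{lem:formal}(ii). For an Arthur multiplier $\alpha$, define $\alpha'$ by $\hat\alpha'(n\nu)=\hat\alpha(\nu)$. Transfer of non-invariant distributions was introduced for base change by Labesse \cite{La2}. The version below has correction terms on Levi subgroups.

\begin{proposition}\label{prop:arch}
Let $f$ be a test function on $G(F_\infty)$. There are test functions $g_L$ on the groups $L(F_\infty)$, with $(g_G)_T=(f_T)'$, such that
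\begin{equation}\label{eq:arch}
J_M(\gamma^n,f_\alpha)=\sum_{L\supset M}|Z_L|^{-1}\sum_{z\in Z_M}J_M^L(z\gamma,g_{L,\alpha'})
\end{equation}
for all multipliers $\alpha$, all $M$, and all $n$-regular $\gamma\in M(F_\infty)$.
\end{proposition}
\begin{proof}
We may assume that $\gamma\in T$. By \eqref{eq:JI} and \eqref{eq:inv}, the left side of \eqref{eq:arch} minus the right side, for the trivial multiplier, is
\[ \sum_{R\supset M}\ \sum_{z\in Z_M/Z_R}I_M^R(z\gamma,\beta_R),\qquad
\beta_R:=(\phi_R^Gf)'-\sum_{L\supset R}|Z_L|^{-1}\sum_{z\in Z_R}(\phi_R^Lg_L)(z\,\cdot). \]
The equations $\beta_R=0$ are preserved by multipliers, so it suffices to solve them.

Suppose that $g_L$ has been chosen with $\beta_L=0$ for all $L\supsetneq R$. Compute $\beta_R$ with the provisional value $g_R=0$. It is smooth, $(T\cap K)$-finite, and invariant under $W^R$ and $Z_R$. By the formula above with $M=R$, it is the difference of the two sides of \eqref{eq:arch}, so it has compact support. It therefore equals $(g_R)_T$ for a test function $g_R$. With this choice $\beta_R=0$.
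\end{proof}

We write $f'$ for $g_G$. Formula \eqref{eq:weyl} applies to the pair $(f,f')$.

\section{Transfer: the non-archimedean case}

In this section $k$ is non-archimedean.

\subsection{Induction of matched pairs}

Let $h$ be a test function on $\tilde L$ or $L'$, supported where $D^{G/L}(x):=\det(1-\mathrm{Ad}\,x\mid\fg/\mathfrak l)$ is non-zero. On that set the map $(y,x)\mapsto y^{-1}xy$, with $y\in K$, is a submersion. Let $\Ind h$ be the push-forward of $|D^{G/L}(x)|^{1/2}h(x)\,dx\,dy$. This construction extends Labesse's elementary functions \cite{La1}.

\begin{lemma}\label{lem:ind}
If $(h,h')$ is a matched pair for $L$ with such supports, then $(\Ind h,\Ind h')$ is matched.
\end{lemma}
\begin{proof}
Let $\gamma$ be elliptic in $M$. The set of $y$ with $y^{-1}\gamma y\in L$ is the union of the cosets $wL(k)$, for $w\in W/W^L$ with $M\subset{}^wL$. For $x\in{}^wL(k)$ we have $H_P(x)=H_{P\cap{}^wL}(x)$. So $v_M^Q(x)$ equals $v_M^{Q\cap{}^wL}(x)$ if $M_Q\subset{}^wL$, and it vanishes otherwise. The Weyl integration formula now gives, on either cover,
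\[ J_M^Q(\gamma,\Ind h)=\sum_{w\in W/W^L,\ M_Q\subset{}^wL}J_M^{Q\cap{}^wL}(\gamma,{}^wh). \]
Conditions (M1)--(M3) follow term by term, and Lemma \ref{lem:formal}(i) applies.
\end{proof}

\begin{lemma}\label{lem:reg}
Every test function on $\tG$ with regular support has the same orbital integrals as the first member of a regular matched pair.
\end{lemma}
\begin{proof}
By the last formula, it has the same orbital integrals as a sum of functions $\Ind h$, with $h$ supported on $G$-regular elliptic elements of some $\tilde L$. The function $\gamma\mapsto J_L^L(\gamma^n,h)$ is locally constant, and its support is a set of elliptic $n$-regular elements that is compact modulo conjugation. So it is the orbital integral of a function $h'$ supported on that set. The pair $(h,h')$ is matched, because all terms with $M\neq L$ vanish. Apply Lemma \ref{lem:ind}.
\end{proof}

For $a\in A_L'$, the element $a^n$ is central in $\tilde L$. Put $h_a(x):=h(a^{-n}x)$ and $h'_a(x):=h'(a^{-1}x)$. If $(h,h')$ is matched, so is $(h_a,h_a')$.

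\begin{lemma}\label{lem:jac}
Let $\Pi$ and $\Pi'$ be admissible virtual representations with $\tr\Pi(f)=\tr\Pi'(f')$ for all matched pairs. Let $P\in\mathcal P(L)$, and let $(h,h')$ be a matched pair for $L$. Then
\[ \tr r_P\Pi(h)=\tr r_P\Pi'(h'). \]
If $L=T_0$, the hypothesis is needed only for regular pairs.
\end{lemma}
\begin{proof}
Suppose that $a$ contracts the unipotent radical of $P$ strongly enough. Casselman's theorem \cite{Ca}, whose proof applies to covers (cf.\ \cite[\S14]{FK}), gives $\tr\pi(\Ind h_a)=\tr r_P\pi(h_a)$, and likewise on $G'$. So $\tr r_P\Pi(h_a)=\tr r_P\Pi'(h'_a)$ for such $a$. By admissibility, both sides are finite combinations of characters of $A_L'$. They therefore agree at $a=1$. If $L=T_0$, the pairs used are regular.
\end{proof}

\subsection{Euler--Poincar\'e functions}

\begin{proposition}\label{prop:EP}
There are matched pairs $(h_m,h_m')$, defined for all large $m$, with the following properties.
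\begin{enumerate}
\item[(a)] For irreducible $\sigma$ and $\sigma'$, the sequences $\tr\sigma(h_m)$ and $\tr\sigma'(h'_m)$ are eventually constant.
\item[(b)] If $\sigma$ is supercuspidal, the sequence $\tr\sigma(h_m)$ is non-negative and non-decreasing, and its limit is positive.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G^1\subset G(k)$ be the kernel of $H_G$, and let $C$ be a closed chamber of the reduced building. For a facet $x$, let $G_x$ be its stabilizer in $G^1$, and let $U_x=\exp(\varpi^m\fg_{x,0+})$ be the Moy--Prasad group of level $m+$. For small $X$, lift $\exp X$ to either cover as the $N$-th power of a lift of $\exp(X/N)$. This lift commutes with conjugation. For large $m$ it is a homomorphism on every $U_x$. Let $e_x$ be the idempotent of $U_x$, and put
\[ \phi_m:=\sum_{x\subset C}(-1)^{\dim x}\vol(G_x)^{-1}e_x. \]

\emph{Traces of $\phi_m$.} Let $\sigma$ be irreducible. If all $\sigma^{U_x}$ vanish, then $\tr\sigma(\phi_m)=0$. Otherwise the spaces $\sigma^{U_x}$ span $\sigma$, and the Schneider--Stuhler complex $\bigoplus_x\sigma^{U_x}$ is a resolution of $\sigma$ \cite{SS}. For covers this follows from \cite[Theorem 2.4]{MS}, which treats any consistent system of idempotents. Consistency is deduced from relations inside the groups $U_x$, and these hold in the cover.

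The terms of the resolution are finitely generated projective modules for the preimage of $G^1$. Define the rank of such a module, given by an idempotent matrix $(e_{ij})$ over the Hecke algebra, as $\sum_ie_{ii}(1)$. The orbit of $x$ contributes the rank $\dim\sigma^{U_x}/\vol(G_x)$. So $\tr\sigma(\phi_m)$ is the alternating sum of the ranks, which does not depend on the resolution. A supercuspidal $\sigma$ is itself projective, and its rank is a sum of formal degrees. Thus $\phi_m$ satisfies (a) and (b) on each cover.

\emph{Cuspidality.} Put $d=\dim G$. We have $\phi_m(\exp X)=q^{md}\varphi(\varpi^{-m}X)$, where the Fourier transform of $\varphi$ is a multiple of $\sum_{x\subset C}(-1)^{\dim x}\vol(G_x)^{-1}1_{\fg^*_{x,0}}$. Let $Y$ be regular, with centralizer $T$. The set $\{x:Y\in\fg^*_{x,0}\}$ is convex or empty. Kottwitz's computation \cite[\S2]{Ko2} shows that the orbital integral of this sum at $Y$ is a multiple of the Euler--Poincar\'e measure of $T(k)\cap G^1$. It vanishes unless $T$ is elliptic. The Fourier transform commutes with constant terms, so the non-elliptic orbital integrals of $\varphi$ vanish too.

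By \cite[\S2.7]{W2}, transported by the exponential, there is a very cuspidal function $\varphi_1$ with the same orbital integrals as $\varphi$. Very cuspidal means that $\int_{\mathfrak u}\varphi_1(X+U)\,dU=0$ for every proper parabolic subalgebra $\mathfrak m+\mathfrak u$ and every $X\in\mathfrak m$. Define anti-genuine functions by
\[ h_m(\exp X):=q^{md}\varphi_1(\varpi^{-m}X),\qquad h'_m(z\exp X):=|n|^{(d-r)/2}h_m(\exp nX)\quad(z\in Z_G) \]
for small $X$, and by zero elsewhere. Then $h_m$ has the same traces as $\phi_m$. The function $h_m'$ has the same traces as $|n|^{-(d+r)/2}$ times the sum of the $Z_G$-translates of $\phi_{m-\mathrm{val}(n)}$. This proves (a) and (b).

\emph{Matching.} All terms with $Q\neq G$ vanish, because $\varphi_1$ is very cuspidal. Let $\gamma$ be elliptic in $M$. By Lemma \ref{lem:tors}(iii), both sides of (M3) vanish unless $\gamma\in\mu_eZ_M\exp X$ with $X$ small. So we may take $\gamma=\exp X$. Only $z=1$ then contributes to the right side. The two sides agree because $|D(nX)|^{1/2}=|n|^{(d-r)/2}|D(X)|^{1/2}$.
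\end{proof}

\subsection{Proof of the weighted fundamental lemma}\label{sec:FL}

We use the following theorem. In equal characteristic it is \cite[Theorem 1.1]{HD}, which extends the work of Ng\^o and of Chaudouard and Laumon. It passes to characteristic zero by \cite{W1}.

\begin{theorem}\label{th:WFL}
Let $k/\Q_p$ be unramified, and let $H$ be an unramified group over $k$, with $p$ large in terms of its root datum. Let $R$ be a Levi subgroup, and let $(R^!,s_R)$ be an unramified elliptic endoscopic datum for $R$. For $H$-regular $Y\in\mathfrak r^!(k)$,
\[ \sum_X\Delta(Y,X)\,J_R^H(X,1_{\mathfrak h(\fo)})=\sum_s\frac{[Z(\hat R^!)^\Gamma:Z(\hat R)^\Gamma]}{[Z(\hat H_s^!)^\Gamma:Z(\hat H)^\Gamma]}\,S_{R^!}^{H_s^!}(Y). \]
Here $X$ runs over the conjugacy classes in $\mathfrak r(k)$, and $s$ over the elements of $s_RZ(\hat R)^\Gamma/Z(\hat H)^\Gamma$ for which the datum $H_s^!$ is elliptic. The case $R^!=R$ is the inductive definition of the functions $S$.
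\end{theorem}

We need only the case of automorphic induction. Let $E/k$ be unramified of odd degree $d$, and let $\omega$ be an unramified character of $k^\times$ of order $d$. Let $V=V_1\oplus\dots\oplus V_l$ be a sum of $E$-vector spaces with $\fo_E$-lattices $\Lambda_j$. Put $H=\GL_k(V)$ and $R=\prod_j\GL_k(V_j)$, and let $\mathbf 1$ be the characteristic function of $\End_\fo(\bigoplus\Lambda_j)$. For $\sigma\in\Gal(E/k)^l$, taken modulo the diagonal, let $H_\sigma\subset H$ be the centralizer of $E$ acting on $V_j$ through $\sigma_j$. The stabilizers of the lattice have volume $1$.

\begin{lemma}\label{lem:AI}
Let $X\in\bigoplus_j\End_E(V_j)$ be regular semisimple in $\mathfrak h$, with centralizer $T$. Then
\[ |D^H(X)|^{1/2}\int_{T\backslash H}\mathbf 1(g^{-1}Xg)\,\omega(\det g)\,v_R(g)\,dg=\sum_\sigma|D^{H_\sigma}(X)|^{1/2}\int_{T\backslash H_\sigma}\mathbf 1(g^{-1}Xg)\,v_R(g)\,dg. \]
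\end{lemma}
\begin{proof}
We may assume that $d>1$, that $X$ has trace zero, and that $X$ preserves the lattices $\Lambda_j$. Apply Theorem \ref{th:WFL} to $\SL(V)$, to its Levi subgroup $R\cap\SL(V)$, and to the datum $R^!=\SL(V)\cap\prod_j\GL_E(V_j)$ attached to $\omega$.

The element $s=s_R\cdot(t_1,\dots,t_l)$ is elliptic exactly when all $t_j/t_1$ lie in $\mu_d$. The resulting groups are the $H_\sigma\cap\SL(V)$, and both indices in the coefficient equal $d$. In the definition of $S$ for these groups, every $s\neq1$ gives a proper Levi subgroup, which is not elliptic. So $S$ is the sum of the weighted orbital integrals over a stable class in $\mathfrak r^!$.

The stable classes of $X$ in $\mathfrak r$ and in $\mathfrak r^!$ are orbits of $R$ and of $\prod_j\GL_E(V_j)$. Also, the determinant maps the stabilizer of the lattice onto $\fo^\times$, both in $H$ and in $H_\sigma$. The sums over rational classes therefore combine into the integrals of the lemma. Thus the lemma holds with the factor $\Delta(X,X)$ on its left side.

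It remains to show that $\Delta(X,X)=1$. The transfer factor is $1$ on the Kostant section \cite{Ko3}, where the lattice is cyclic over $\fo[X]$. So $\Delta(X,X)$ is $\omega(\varpi)^{\pm1}$ raised to the total length of the modules $\Lambda_j/\fo[X]v_j$, where $v_j\in\Lambda_j$ is a cyclic vector. The length of $\Lambda_j/\fo_E[X]v_j$ is divisible by $d$. Let $P$ be the characteristic polynomial of $X$ on $V_j$ over $E$. A comparison of discriminants shows that $\fo_E[X]v_j/\fo[X]v_j$ has length
\[ \sum_{\{\sigma,\tau\}}\mathrm{val}\,\mathrm{Res}(\sigma P,\tau P), \]
summed over the two-element subsets of $\Gal(E/k)$. As $d$ is odd, the Galois group permutes these subsets freely. So this length is also divisible by $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:FL}]
We use descent by the topological Jordan decomposition, as in \cite[\S8]{L1}. Constant terms of units are units, and $Z_L\subset K$. This gives (M1) and (M2), and it reduces (M3) to the case $L=G$. We may assume that $\gamma$ is compact and elliptic in $M$, with centralizer $T$.

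Let $\epsilon u$ be the topological Jordan decomposition of the image of $\gamma$, and put $\eta=\epsilon^n$. If $\eta$ is not conjugate into $K$, both sides of (M3) vanish. Otherwise, by the Iwasawa decomposition, we may conjugate in $M(k)$ so that $\eta\in K$.

The eigenspaces of $\eta$ give a decomposition $G_\eta=\prod_iH_i$. Each $H_i$ is a symplectic group, an unramified unitary group, or a group $\GL_{k_i}(V)$ with $k_i/k$ unramified. The objects $T$, $Z_M$, $\epsilon$, $\eta$ and $M_\eta=\prod_iR_i$ decompose accordingly. Let $\omega$ be the character of $G_\eta(k)$ given by the commutator with $\eta$ in $\tG$. By (C2), its restriction $\omega_i$ to $H_i$ is the commutator with $\eta_i$. We describe the two kinds of factor.

\emph{Symplectic and unitary factors.} Here the order of $\eta_i$ divides $2$ or some $q^a+1$. It is prime to $n$, since $q\equiv1\bmod n$. Hence $\omega_i=1$, and $\eta_i$ has a central $n$-th root. After multiplying $\gamma$ by an element of $Z_M$, we may assume that $\epsilon_i$ is this root. For $z_i\neq1$ in the corresponding factor of $Z_M$, the centralizer of $z_i\epsilon_i$ is a proper Levi subgroup of $H_i$.

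\emph{Linear factors.} Here $\eta_i\in k_i^\times$. Put $E=k_i(\theta)$ with $\theta^n=\eta_i$. This extension is unramified, and its degree $d$ is the order of $\eta_i$ in $k_i^\times/k_i^{\times n}$. The character $\omega_i$ is trivial on $K\cap H_i$. By (C3), applied to the diagonal torus of $H_i$, it has order $d$.

Write $R_i=\prod_j\GL_{k_i}(V_j)$. On $V_j$ the torus $T$ generates a field, in which $\epsilon_i$ generates a copy of $E$. After multiplying $\gamma$ by an element of $Z_M$ and conjugating in $R_i$, we may assume that $\epsilon_i$ acts as $\theta$ and preserves the lattice. For $z_i=(z_{ij})_j$, the centralizer of $z_i\epsilon_i$ has the same split centre as $H_i$ exactly when all $z_{ij}/z_{i1}$ lie in $\mu_d$. As $z_i$ varies modulo scalars, these centralizers are the groups $H_\sigma$ of Lemma \ref{lem:AI}.

Now $\epsilon\in K$, and by anti-genuineness we may take $\gamma=\epsilon u$ in $G'$. Topologically unipotent elements have unique topologically unipotent lifts, since $p\nmid N$. Therefore, for a suitable sign convention in $\omega$,
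\[ f_K(g^{-1}\gamma^ng)=\omega(g)\,1_K(g^{-1}ug),\qquad g\in G_\eta(k). \]
If $g^{-1}\eta g\in K$, then $g\in G_\eta(k)K$ by \cite[Proposition 7.1]{Ko1}, and the same holds for $z\epsilon$. Hence
\begin{align*}
J_M(\gamma^n,f_K)&=|D^{G_\eta}(u)|^{1/2}\int_{T\backslash G_\eta}1_K(g^{-1}ug)\,\omega(g)\,v_M(g)\,dg,\\
J_M(z\gamma,f'_K)&=|D^{G_{z\epsilon}}(u)|^{1/2}\int_{T\backslash G_{z\epsilon}}1_K(g^{-1}ug)\,v_M(g)\,dg.
\end{align*}

On either centralizer $H$, the weight $v_M$ equals $v_{M\cap H}^H$ if $A_H=A_G$, and it vanishes otherwise. Since $G_{z\epsilon}\subset G_\eta$, both sides of (M3) vanish unless $A_{G_\eta}=A_G$. In that case both are products over $i$. For a symplectic or unitary factor only $z_i=1$ contributes, and the two factors coincide. For a linear factor they are equal by Lemma \ref{lem:AI}, with $X$ the component of $u$.
\end{proof}

\section{Comparison of the trace formulas}

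We consider pairs $f=f_\infty\otimes f^\infty$ and $f'=f_\infty'\otimes f'^\infty$ of the following kind, which we call \emph{global pairs}. The function $f_\infty$ is arbitrary, and $f'_\infty=g_G$ is given by Proposition \ref{prop:arch}. At each finite place the pair $(f_v,f_v')$ is matched. It is the pair of units at almost all places, and it is regular at one place at least.

\subsection{The geometric sides}

Let $J^{\tG}$ and $J^{L'}$ denote the non-invariant trace formulas \cite[I, III]{L2}.

\begin{proposition}\label{prop:geom}
For a global pair and any multiplier $\alpha$,
\[ J^{\tG}(f_\alpha)=\sum_L\frac{|W^L|}{|W|\,|Z_L|}\,J^{L'}\bigl(g_{L,\alpha'}\otimes f'^\infty_{Q}\bigr), \]
where $Q$ is any element of $\mathcal P(L)$.
\end{proposition}
\begin{proof}
Only regular semisimple classes contribute. So the left side is
\[ \sum_M\frac{|W^M|}{|W|}\sum_\delta\vol\bigl(T(F)\backslash T(\A)^1\bigr)\,J_M(\delta,f_\alpha). \]
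Here $\delta$ runs over the $G$-regular elliptic classes of $M(F)$ that are central in the preimage of their centralizer $T(\A)$. By (C3) and Lemma \ref{lem:tors}(iv), these are the classes $\gamma^n$ with $\gamma\in T(F)$. Each comes from exactly $|Z_M|$ classes $\gamma$, because an element conjugating $\gamma$ to $z\gamma$ centralizes $\delta$.

It therefore suffices to prove that
\[ J_M(\gamma^n,f_\alpha)=\sum_{L\supset M}|Z_L|^{-1}\sum_{z\in Z_M}J_M^L\bigl(z\gamma,g_{L,\alpha'}\otimes f'^\infty_Q\bigr). \]
The pair $(f^\infty,f'^\infty)$ is matched, by Theorem \ref{th:FL} and Lemma \ref{lem:formal}(ii). By \eqref{eq:split} and (M2), the right side equals
\[ \sum_{R\supset M}\ \sum_{z\in Z_M/Z_R}J_M^R(z\gamma,f'^\infty)\Bigl(\sum_{L\supset R}|Z_L|^{-1}\sum_{y\in Z_R}J_R^L(yz\gamma,g_{L,\alpha'})\Bigr). \]
The bracket is $J_R(\gamma^n,f_{\infty,\alpha})$ by \eqref{eq:arch}. Now apply (M3) and \eqref{eq:split}.
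\end{proof}

\subsection{The discrete parts}

Let $I_\nu$ and $I'_\nu$ be the discrete parts of the trace formulas of $\tG$ and $G'$ at the infinitesimal character $\nu$.

\begin{proposition}\label{prop:disc}
For a global pair, $I_\nu(f)=I'_{n\nu}(f')$.
\end{proposition}
\begin{proof}
We follow \cite[Ch.~2, \S15]{AC}. The spectral side is a sum $J=\sum_tJ_t$, where $t$ is the norm of the imaginary part of the infinitesimal character. Each $J_t$ is a sum over Levi subgroups $R$ of absolutely convergent integrals over $i\fa_R^*$. The term $R=G$ is the integral of the discrete part. For a given $f$, finitely many terms occur with $t$ bounded. There are constants $C$, $\kappa$ and $\rho$, depending on $f$, such that
\[ \sum_{t>t_0}|J_t(f_\alpha)|\leq Ce^{\kappa b}\sup\{|\hat\alpha(\mu)|:\mu\in\mathfrak h_u^*(\rho),\ \|\mathrm{Im}\,\mu\|\geq t_0\} \]
whenever $\alpha$ is supported in the ball of radius $b$. Here $\mathfrak h_u^*(\rho)$ is the set of Hermitian infinitesimal characters with real part of norm at most $\rho$. For these facts see \cite[II, \S\S4, 6]{A3}, and \cite[III, IV]{L2} for covers.

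Take $\rho$ large enough for all the terms in Proposition \ref{prop:geom}. By \cite[Ch.~2, Lemma 15.2]{AC} there is a smooth multiplier $\alpha$ with $0\leq\hat\alpha\leq1$ on $\mathfrak h_u^*(\rho)$, where the value $1$ is taken exactly on $W\nu$ modulo $i\fa_G^*$. In this statement $W$ denotes the complex Weyl group of $G(F_\infty)$. Apply Proposition \ref{prop:geom} to the convolution powers $\alpha^{*m}$, and let $m\to\infty$.

For $t_0$ large the tails tend to $0$, since $\hat\alpha$ decreases rapidly. In the remaining terms, every integral over $i\fa_R^*$ with $R\neq G$ tends to $0$ by dominated convergence. This includes all the terms of $J^{L'}$ for $L\neq G$. We obtain
\[ \int_{i\fa_G^*}I_{\nu+\lambda}(f)\,d\lambda=|Z_G|^{-1}\int_{i\fa_G^*}I'_{n\nu+\lambda}(f')\,d\lambda=\int_{i\fa_G^*}I'_{n(\nu+\lambda)}(f')\,d\lambda. \]
Translate $f_\infty$ by central elements and apply Fourier inversion.
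\end{proof}

We now separate the Hecke families. The next lemma replaces a fundamental lemma for the full Hecke algebra. It is in the spirit of \cite{La1}.

\begin{lemma}\label{lem:sph}
Let $\Xi$ be a finite combination of Iwahori-spherical irreducible representations of $G^\flat(k)$. Suppose that $\tr r_P\Xi(1_{aK_L})=0$ for all $L$, all $P\in\mathcal P(L)$ and all $a\in A_L(k)$. Then every $K$-spherical representation has coefficient $0$ in $\Xi$.
\end{lemma}
\begin{proof}
For a torus this is linear independence of characters. By induction, $r_P\Xi$ has no spherical term when $P$ is proper. In particular $r_B\Xi=0$ for a Borel subgroup $B$. Let $\pi$ be the spherical constituent of the unramified principal series $I(\chi)$.

Suppose that the centralizer $L$ of $\mathrm{Re}\,\chi$ is proper. Then $\pi$ is the Langlands quotient attached to the spherical constituent $\sigma$ of $I^L(\chi)$, and $\sigma$ occurs in $r_P\pi$ for a suitable $P\in\mathcal P(L)$. By the geometric lemma, $\sigma$ occurs only once in $r_PI(\chi)$. So the coefficient of $\pi$ in $\Xi$ is that of $\sigma$ in $r_P\Xi$, which is $0$.

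Now let $\chi$ be essentially unitary. If $I(\chi)$ is irreducible, use $r_B\Xi=0$. Otherwise, by \cite{Ke}, $G^\flat$ has a symplectic factor and $I(\chi)=\pi\oplus\pi^-$. The two summands are induced from the two summands $\sigma,\sigma^-$ of a principal series of $L=\GL(1)^{r-1}\times\SL(2)$, with $\sigma$ spherical. Since $r_B\Xi=0$, the corresponding part of $\Xi$ is $b(\pi-\pi^-)$ for some $b$.

If $L$ is proper, then $r_P(\pi-\pi^-)=\sum_ww(\sigma-\sigma^-)$, summed over the relative Weyl group of $L$. This has spherical terms, so $b=0$. If $L=G^\flat$, then $\pi$ is the only spherical representation with its central character that has not been treated. The hypothesis for $P=G^\flat$ then gives $b=0$.
\end{proof}

\begin{proposition}\label{prop:sep}
Let $S\supset S_0$, and let $(f,f')$ be a global pair equal to the units outside $S$. Then, for all $c$ and $\nu$, the parts of $I^S_c(\tG)$ and $I^S_c(G')$ with infinitesimal characters $\nu$ and $n\nu$ have equal traces on $f_S$ and $f'_S$.
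\end{proposition}
\begin{proof}
Finitely many families $(c_v)_{v\notin S}$ contribute to $I_\nu(f)$ or to $I'_{n\nu}(f')$. Choose a finite set $V$ of places outside $S$ that separates them. In Proposition \ref{prop:disc}, let the pairs at $V$ vary and keep the others fixed. The two sides are then admissible virtual representations of $\tG_V$ and $G'_V$.

Their Iwahori-spherical parts are finite. By \S\ref{sec:hecke} we may form their difference $\Xi$. Lemma \ref{lem:jac}, applied to the translates of the units of the Levi subgroups, shows that $\Xi$ satisfies the hypothesis of Lemma \ref{lem:sph} for tensor products over $V$. Apply that lemma one place at a time.
\end{proof}

\subsection{Proof of Theorems \ref{th:weak} and \ref{th:comp}}

An infinite sum of characters can vanish on the regular set. The next proposition rules this out in our situation.

\begin{proposition}\label{prop:pos}
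Fix $c$. Suppose that, for every $S\supset S_0$, both $I_c^S(G')$ and the sum of the terms with $M\neq G$ in $I_c^S(\tG)$ are finite (resp.\ zero). Then $L^2_c(\tG)^{K^S}$ has finite length (resp.\ is zero) for every $S\supset S_0$.
\end{proposition}
\begin{proof}
Choose $w\notin S$ and put $S^+=S\cup\{w\}$. Fix $\nu$. Finitely many irreducible representations of $G(F_\infty)$ have infinitesimal character $\nu$. Choose $f_\infty$ with trace $1$ on each of them. Let $\Pi$ be the sum of the non-archimedean components of the constituents of $L^2_c(\tG)^{K^{S^+}}$ with infinitesimal character $\nu$. It is an admissible representation. Proposition \ref{prop:sep} gives
\[ \tr(\Pi+\Xi)(f)=\tr\Xi'(f') \]
for all products of matched pairs at the finite places of $S^+$ that are regular at $w$. Here $\Xi$ and $\Xi'$ are finite. They vanish for all but finitely many $\nu$ (resp.\ for all $\nu$).

Let $P=(P_v)$ be a tuple of standard parabolic subgroups, with $P_w$ a Borel subgroup. We claim that $r_P\Pi$ has finite length, and that it is zero if $\Xi=\Xi'=0$. By induction we may assume this for all smaller tuples. Then $r_P\Pi$ has only finitely many constituents that are not supercuspidal, and none if $\Xi=\Xi'=0$.

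Apply Lemma \ref{lem:jac} at each place to the pairs $(h_m,h_m')$ of Proposition \ref{prop:EP} for the Levi factor of $P_v$. Consider the sum of $\tr\sigma(h_m)$ over the supercuspidal constituents $\sigma$ of $r_P\Pi$. By part (a) of that proposition it is eventually constant, and it is zero if $\Xi=\Xi'=0$. By part (b) there are finitely many such $\sigma$, and none in the second case. This proves the claim.

Finally take $P_v=G$ for $v\neq w$. A representation that is spherical at $w$ has non-zero Jacquet module there, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
Use induction on $\dim G$. Suppose that $c$ does not come from the discrete spectrum of any $M'$. Then $I_c^S(G')=0$. By induction, $c$ does not come from the discrete spectrum of any proper $\tilde M$. Proposition \ref{prop:pos} gives $L^2_c(\tG)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
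By Theorem \ref{th:weak}, (E1) and \cite{JS,MW1}, finitely many pairs $(M,c_M)$ contribute to \eqref{eq:Idisc} for either cover, and $I_c^S(G')$ is finite. Induction on $\dim G$ and Proposition \ref{prop:pos} give the finiteness assertions.

Now apply Proposition \ref{prop:sep}, with arbitrary $f_\infty$ and with the pairs of Lemma \ref{lem:reg} at the finite places of $S$. We have $\prod_{v\in S}|n|_v=1$. So \eqref{eq:weyl} shows that the character of $I_c^S(\tG)$ equals $\Lift_SI^S_c(G')$ on the regular set. Both are locally integrable functions, so they are equal.
\end{proof}

\section{The discrete spectrum}

It remains to separate the term $M=G$ in \eqref{eq:Idisc} from the others. Each argument below involves finitely many groups and parameters. We take $S$ large enough for all of them and omit the superscript $K^S$. We write $\times$ and $\rtimes$ for parabolic induction.

\subsection{General linear groups}

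The following fact about linear groups is known to experts. We include a proof because the sign is essential.

\begin{lemma}\label{lem:sign}
Let $\tau$ be a discrete automorphic representation of $\GL(m,\A)$. The operator $\sM(w)$ that exchanges the factors of $\tau\times\tau$ is $-1$.
\end{lemma}
\begin{proof}
For cuspidal $\tau$ this is \cite[Proposition 6.3]{KS}. In general $\tau\times\tau$ is irreducible, so $\sM(w)$ is a scalar. By \cite{MW1}, the constant term embeds $\tau$ in $\rho_{x_1}\times\dots\times\rho_{x_b}$. Here $\rho$ is cuspidal, $\rho_x=\rho|\det|^x$ and $x_i=i-(b+1)/2$.

Let $A(\lambda)$ be the restriction to $\tau_\lambda\times\tau_{-\lambda}$ of the intertwining operator that puts the exponents in the order $x_1+\lambda,x_1-\lambda,\dots,x_b+\lambda,x_b-\lambda$. Then
\[ A(-\lambda)\,\sM(w,\lambda)=B(\lambda)\,A(\lambda), \]
where $B(\lambda)$ exchanges $b$ adjacent pairs. The cuspidal case gives $B(0)=(-1)^b$.

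The normalizing factor of $A(\lambda)$ is, up to $\epsilon$-factors,
\[ \prod_{i>j}\frac{L(i-j+2\lambda,\rho\times\rho^\vee)}{L(i-j+1+2\lambda,\rho\times\rho^\vee)}. \]
It has a pole of order $b-1$ at $0$. The normalized local operators are holomorphic there \cite{MW1}, and they do not vanish on $\tau_v\times\tau_v$. Indeed, the operator from the decreasing to the increasing order of all the exponents is non-zero, and it factors through $\tau_v\times\tau_v$ and these operators. So $A$ has a pole of exact order $b-1$. Comparing leading terms gives $(-1)^{b-1}\sM(w)=(-1)^b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:GL}]
By Theorem \ref{th:weak}, only the families $c$ of sums $\tau_1\boxplus\dots\boxplus\tau_l$ of discrete representations can occur. If $l=1$, no proper Levi subgroup contributes to \eqref{eq:Idisc} for either cover, by Theorem \ref{th:weak} and \cite{JS}. Theorem \ref{th:comp} then gives $\tilde\tau=\Lift_S\tau_S$. In particular $\tilde\tau\neq0$ exactly when $\tau$ descends.

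Let $l\geq2$. We show by induction on $m$ that $L^2_c(\tG)=0$. By the induction hypothesis, the only proper term in \eqref{eq:Idisc} comes from $\tilde\tau_1\otimes\dots\otimes\tilde\tau_l$. It is absent on both sides unless all $\tau_i$ equal one $\tau$, so assume that they do. If $l=2$, Theorem \ref{th:comp} and Lemma \ref{lem:sign} give
\[ L^2_c(\tG)+\tfrac14\bigl[\sM(w)\mid\tilde\tau\times\tilde\tau\bigr]=-\tfrac14\,\tilde\tau\times\tilde\tau. \]
The operator $\sM(w)$ is an involution. By positivity of multiplicities, $L^2_c(\tG)=0$ and
\begin{equation}\label{eq:minus}
\sM(w)=-1\quad\text{on }\tilde\tau\times\tilde\tau.
\end{equation}
If $l>2$, the symmetric group acts by its sign on both sides, by \eqref{eq:minus}. The proper terms cancel, and $L^2_c(\tG)=0$.

Finally, if $\tilde\tau=\sigma_1\oplus\sigma_2$ with both summands non-zero, then $\sM(w)$ would exchange the subspaces $\sigma_1\times\sigma_2$ and $\sigma_2\times\sigma_1$. This contradicts \eqref{eq:minus}, so $\tilde\tau$ is irreducible.
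\end{proof}

\subsection{Proof of the multiplicity formula}

\begin{lemma}\label{lem:nodesc}
Let $G=\Sp(2r)$, and suppose that the parameter $\psi$ has a summand $\tau$ that does not descend. Then $\Lift_SI_\psi^S(G')=0$.
\end{lemma}
\begin{proof}
Choose $v\in S$ with $\Lift_v\tau_v=0$. The Grothendieck ring of the general linear groups is the polynomial ring on the essentially square-integrable representations $\delta$. By Lemma \ref{lem:kernel}, the kernel of $\Lift_v$ is the ideal generated by those $\delta$ whose central character is non-trivial on $\mu_n$. This ideal is prime.

Now $\tau_v$ is a product of Speh representations $u(\delta,b)$, so one of them, say $u$, lies in the ideal. The standard module of $u$ is a product of unramified twists of $\delta$, and it occurs in $u$ with coefficient $1$. So the central character of $\delta$ is non-trivial on $\mu_n$. As $n$ is odd, $u$ is not self-dual.

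Each parameter $\psi_v^H$ in (E2) therefore factors through a Levi subgroup with a general linear factor carrying $u$, up to a quadratic twist. Endoscopic transfer commutes with parabolic induction. Hence the factor at $v$ of each term in (E2) has the form $u\rtimes\Theta$, again up to a quadratic twist of $u$. Such twists preserve the ideal, so $\Lift_v$ kills this factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Sp}]
By Theorem \ref{th:weak} and (E1), only Hecke families of parameters occur. If $\psi$ is discrete, no proper Levi subgroup contributes to \eqref{eq:Idisc} for either cover. The character formula then follows from Theorem \ref{th:comp} and (E1).

We must show that the other parameters do not occur. We use a supplementary parameter on a larger group, a device due to Arthur \cite[Ch.~5]{A8}. Fix a discrete parameter $\psi_0$, and discrete representations $\tau_1,\dots,\tau_l$ that are pairwise distinct and pairwise non-dual. For $\bk\in\Z_{\geq0}^l$ put
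\[ \psi_\bk:=\psi_0\boxplus k_1(\tau_1\boxplus\tau_1^\vee)\boxplus\dots\boxplus k_l(\tau_l\boxplus\tau_l^\vee). \]
Let $\Lambda_\bk$ and $\Lambda'_\bk$ be the corresponding parts of the discrete spectra of $\tG$ and $G'$, in the appropriate rank. By (E1), $\Lambda'_\bk=0$ for $\bk\neq0$. We must prove the same for $\Lambda_\bk$.

By Theorem \ref{th:GL}, the terms of \eqref{eq:Idisc} for $\psi_\bk$ come from the representations
\[ \tilde\tau^\bj\rtimes\Lambda_{\bk-\bj},\qquad 0\leq\bj\leq\bk, \]
where $\tilde\tau^\bj$ has $j_i$ factors $\tilde\tau_i$. A regular Weyl element exists only if $\tau_i$ is self-dual whenever $j_i>0$.

Suppose first that some $\tau_i$ with $k_i>0$ is not self-dual or does not descend. Then $\Lift_SI^S_{\psi_\bk}(G')=0$, by (E1) in the first case and by Lemma \ref{lem:nodesc} in the second. For $\tG$, only terms with $j_i=0$ occur. Induction on $\bk$ gives $\Lambda_\bk=0$. So we may assume that all the $\tau_i$ are self-dual and descend.

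The stabilizer in \eqref{eq:Idisc} is then a product of the hyperoctahedral groups $B_{j_i}$. Transpositions act by $-1$ on both covers, by Lemma \ref{lem:sign} and \eqref{eq:minus}. So all the elementary sign changes in $B_{j_i}$ act by one involution $s_i$. Hence
\[ |B_j|^{-1}\sum_{w\in B_{j,\rm reg}}|\det(1-w)|^{-1}\sM(w)=a_j+b_js_i, \]
with constants $a_j,b_j$ that are the same for both covers. We have $(a_0,b_0)=(1,0)$ and $(a_1,b_1)=(0,\frac14)$. The regular elements of $B_2$ are $-1$, which acts trivially and has determinant $4$, and two rotations, which act by $-s_i$ and have determinant $2$. So $(a_2,b_2)=(\frac1{32},-\frac18)$.

For $J\subset\{1,\dots,l\}$, let $1_J$ be its indicator vector. Put $s_J=\prod_{i\in J}s_i$ and
\[ \Delta_J:=\bigl[s_J\mid\tilde\tau^{1_J}\rtimes\Lambda_0\bigr]-\Lift_S\bigl[s_J\mid\tau^{1_J}\rtimes\Lambda_0'\bigr]. \]
We know that $\Delta_\emptyset=0$. Since $\Lift_S$ commutes with induction, Theorem \ref{th:comp} for $\psi_\bk$ reads
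\begin{equation}\label{eq:master}
\sum_{\substack{0\leq\bj\leq\bk\\ \bj\neq\bk}}\Bigl[\prod_i(a_{j_i}+b_{j_i}s_i)\Bigm|\tilde\tau^\bj\rtimes\Lambda_{\bk-\bj}\Bigr]
+\sum_{J\subset\mathrm{supp}\,\bk}\ \prod_{i\in J}b_{k_i}\prod_{i\notin J}a_{k_i}\ \tilde\tau^{\bk-1_J}\rtimes\Delta_J=0,
\end{equation}
where the bracket is extended linearly in the operator.

We prove by induction on the non-empty set $J$ that $\Delta_J=0$ and that $\Lambda_\bk=0$ for all $\bk$ with support $J$. For $\bk=1_J$, equation \eqref{eq:master} becomes
\[ \Lambda_{1_J}+4^{-|J|}\Delta_J=0. \]
Choose $i\in J$. For $\bk=1_J+1_{\{i\}}$ it becomes
\[ \Lambda_\bk+\tfrac14\bigl[s_i\mid\tilde\tau_i\rtimes\Lambda_{1_J}\bigr]-\tfrac12\,4^{-|J|}\,\tilde\tau_i\rtimes\Delta_J=0. \]
Eliminating $\Delta_J$ gives
\[ \Lambda_\bk+\bigl[\tfrac12+\tfrac14s_i\mid\tilde\tau_i\rtimes\Lambda_{1_J}\bigr]=0. \]
The operator $\frac12+\frac14s_i$ has positive eigenvalues, and $\tilde\tau_i\neq0$. Hence $\Lambda_{1_J}=0$, and so $\Delta_J=0$. The second sum in \eqref{eq:master} now vanishes for every $\bk$ with support $J$. Induction on $\bk$ gives $\Lambda_\bk=0$.
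\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
The members of the local packet of $\psi_v$ are the representations $\delta_1\times\dots\times\delta_a\rtimes\pi_0$. The $\delta_i$ represent the pairs of summands of $\psi_v$ that are not self-dual. The representation $\pi_0$ is a summand of one induced from self-dual discrete series of general linear groups and a discrete series of a smaller symplectic factor. The central character of a self-dual representation is trivial on $\mu_n$.

If (b) fails at $v$, some $\delta_i$ has central character non-trivial on $\mu_n$, and $\Lift_v$ kills the whole packet. If (b) holds at $v$, then $\Lift_v$ is injective on the span of the packet, by Lemma \ref{lem:kernel}. The corollary now follows from Theorem \ref{th:Sp}. For $e=1$ we have $\epsilon_\psi=1$, so (a) holds.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A1} J.~Arthur, The trace formula in invariant form, \emph{Ann. of Math.} 114 (1981).
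\bibitem{A2} J.~Arthur, The local behaviour of weighted orbital integrals, \emph{Duke Math. J.} 56 (1988).
\bibitem{A3} J.~Arthur, The invariant trace formula I, II, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{A4} J.~Arthur, On elliptic tempered characters, \emph{Acta Math.} 171 (1993).
\bibitem{A5} J.~Arthur, On the Fourier transforms of weighted orbital integrals, \emph{J. reine angew. Math.} 452 (1994).
\bibitem{A6} J.~Arthur, Canonical normalization of weighted characters and a transfer conjecture, \emph{C. R. Math. Acad. Sci. Soc. R. Can.} 20 (1998).
\bibitem{A7} J.~Arthur, A stable trace formula III, \emph{Ann. of Math.} 158 (2003).
\bibitem{A8} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publ. 61, 2013.
\bibitem{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.
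\bibitem{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
\bibitem{CFGK} Y.~Cai, S.~Friedberg, D.~Ginzburg, E.~Kaplan, Doubling constructions for covering groups and tensor product $L$-functions, arXiv:1601.08240.
\bibitem{Ca} W.~Casselman, Characters and Jacquet modules, \emph{Math. Ann.} 230 (1977).
\bibitem{CD} L.~Clozel, P.~Delorme, Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs, \emph{Invent. Math.} 77 (1984).
\bibitem{DGW} P.~Dong, F.~Gao, R.~Wang, Formal degrees of genuine Iwahori-spherical representations, arXiv:2304.06595.
\bibitem{Fl} Y.~Flicker, Automorphic forms on covering groups of $\GL(2)$, \emph{Invent. Math.} 57 (1980).
\bibitem{FK} Y.~Flicker, D.~Kazhdan, Metaplectic correspondence, \emph{Publ. Math. IH\'ES} 64 (1986).
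\bibitem{FO} S.~Friedberg, O.~Offen, On the cubic Shimura lift to $\mathrm{PGL}(3)$: Hecke correspondences, arXiv:2507.06963.
\bibitem{GI} W.~T.~Gan, A.~Ichino, The Shimura--Waldspurger correspondence for $\Mp_{2n}$, \emph{Ann. of Math.} 188 (2018).
\bibitem{HD} C.~Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
\bibitem{JS} H.~Jacquet, J.~Shalika, On Euler products and the classification of automorphic forms II, \emph{Amer. J. Math.} 103 (1981).
\bibitem{Ka} E.~Kaplan, Doubling constructions: the complete $L$-function for coverings of the symplectic group, arXiv:2001.08186.
\bibitem{KP} D.~Kazhdan, S.~J.~Patterson, Towards a generalized Shimura correspondence, \emph{Adv. Math.} 60 (1986).
\bibitem{Ke} D.~Keys, Reducibility of unramified unitary principal series representations of $p$-adic groups and class-1 representations, \emph{Math. Ann.} 260 (1982).
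\bibitem{KS} D.~Keys, F.~Shahidi, Artin $L$-functions and normalization of intertwining operators, \emph{Ann. Sci. ENS} 21 (1988).
\bibitem{Ko1} R.~Kottwitz, Stable trace formula: elliptic singular terms, \emph{Math. Ann.} 275 (1986).
\bibitem{Ko2} R.~Kottwitz, Tamagawa numbers, \emph{Ann. of Math.} 127 (1988).
\bibitem{Ko3} R.~Kottwitz, Transfer factors for Lie algebras, \emph{Represent. Theory} 3 (1999).
\bibitem{La1} J.-P.~Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, \emph{Duke Math. J.} 61 (1990).
\bibitem{La2} J.-P.~Labesse, Noninvariant base change identities, \emph{M\'em. Soc. Math. France} 61 (1995).
\bibitem{L1} W.-W.~Li, Transfert d'int\'egrales orbitales pour le groupe m\'etaplectique, \emph{Compos. Math.} 147 (2011); arXiv:0906.4053.
\bibitem{L2} W.-W.~Li, La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. I, \emph{J. reine angew. Math.} 686 (2014); II, \emph{Ann. Sci. ENS} 45 (2012); III, \emph{Math. Ann.} 356 (2013); IV, \emph{Ann. Inst. Fourier} 64 (2014).
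\bibitem{L3} W.-W.~Li, Stable conjugacy and epipelagic $L$-packets for Brylinski--Deligne covers of $\Sp(2n)$, \emph{Selecta Math.} 26 (2020).
\bibitem{L4} W.-W.~Li, Stabilization of the trace formula for metaplectic groups, arXiv:2109.06581.
\bibitem{L5} W.-W.~Li, Arthur packets for metaplectic groups, arXiv:2410.13606.
\bibitem{MS} R.~Meyer, M.~Solleveld, Resolutions for representations of reductive $p$-adic groups via their buildings, \emph{J. reine angew. Math.} 647 (2010).
\bibitem{Me} P.~Mezo, Comparisons of general linear groups and their metaplectic coverings II, \emph{Represent. Theory} 5 (2001).
\bibitem{MVW} C.~M{\oe}glin, M.-F.~Vign\'eras, J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem{MW1} C.~M{\oe}glin, J.-L.~Waldspurger, Le spectre r\'esiduel de $\GL(n)$, \emph{Ann. Sci. ENS} 22 (1989).
\bibitem{MW2} C.~M{\oe}glin, J.-L.~Waldspurger, La formule des traces locale tordue, \emph{Mem. Amer. Math. Soc.} 251 (2018).
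\bibitem{Sa} G.~Savin, Local Shimura correspondence, \emph{Math. Ann.} 280 (1988).
\bibitem{SS} P.~Schneider, U.~Stuhler, Representation theory and sheaves on the Bruhat--Tits building, \emph{Publ. Math. IH\'ES} 85 (1997).
\bibitem{W1} J.-L.~Waldspurger, Endoscopie et changement de caract\'eristique: int\'egrales orbitales pond\'er\'ees, \emph{Ann. Inst. Fourier} 59 (2009).
\bibitem{W2} J.-L.~Waldspurger, Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad, 2e partie, \emph{Ast\'erisque} 346 (2012).

\end{thebibliography}

\end{document}
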